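\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\lca}{\mathrm{lca}}
\newcommand{\sz}{\mathrm{sz}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\Slow}{\textnormal{\textsc{Slow}}}
\newcommand{\Fast}{\textnormal{\textsc{Fast}}}
\newcommand{\Batch}{\textnormal{\textsc{Batch}}}
\newcommand{\Cut}{\textnormal{\textsc{Cut}}}
\newcommand{\Combine}{\textnormal{\textsc{Combine}}}
\newcommand{\Scan}{\textnormal{\textsc{Scan}}}

\begin{document}

\title{Constant factor approximations to edit distances of\\ unordered trees in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\epsilon>0$, the constrained edit distance of two unordered labeled rooted trees with $n$ vertices and degree $n^{o(1)}$ can be approximated within a constant factor $R(\epsilon)$ by a randomized algorithm in time $O(n^{1+\epsilon})$. There is no additive error, and the edit costs may come from any metric whose deletion costs lie in a polynomial range. The same holds for the degree-2 distance and, with unit costs, for the top-down distance. To our knowledge, no strongly subquadratic constant factor approximation was known for any of these distances, even on binary trees.
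\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{degree-2 edit distance}~\cite{ZWS96} of two labeled rooted trees $S,T$ with no order among siblings, written $d(S,T)$, is the least cost of turning $S$ into a copy of $T$ by three kinds of operations: relabeling a vertex, deleting a vertex that has at most one child (the child takes its place), and the inverse insertion. It has two close relatives, both defined formally in Section~\ref{sec:main}. The \emph{constrained distance} of Zhang~\cite{Zha96} asks only that separate subtrees be matched to separate subtrees. The \emph{top-down distance}, the unordered form of Selkow's distance~\cite{Sel77}, lets only leaves be inserted and deleted. These are the standard tractable ways to compare unordered trees, as the unrestricted edit distance is NP-hard~\cite{ZSS92}. On paths, the first two are the edit distance of strings.

For bounded degree, all three can be computed in quadratic time by dynamic programming~\cite{Zha96,ZWS96}. The Strong Exponential Time Hypothesis rules out strongly subquadratic exact algorithms, already for paths in the first two cases~\cite{BI15} and for unlabeled binary trees in the third~\cite{ABHVZ16}. For strings, a constant factor approximation takes time only $n^{1+\epsilon}$~\cite{AN20}. Is this still so when the input branches and the branches can be permuted? We know of no earlier constant factor approximation in time $n^{2-\Omega(1)}$. We show that time $n^{1+\epsilon}$ suffices for all trees of degree $n^{o(1)}$.

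Labels come from a set $\Sigma$ with a metric $\rho$. Evaluating $\rho$ and arithmetic on costs take constant time. Changing $a$ to $b$ costs $\rho(a,b)$, and inserting or deleting a vertex labeled $a$ costs its \emph{weight} $\omega(a)$. We allow two cost models, each of which includes unit costs.
\begin{itemize}
\item \emph{Metric costs.} There is a \emph{blank} label $\bot$, $\omega(a)=\rho(a,\bot)$, and all nonzero weights lie in $[1,W]$, where $W\ge2$.
\item \emph{Unit weights.} All weights are $1$, the metric $\rho$ is arbitrary, and we put $W=2$.
\end{itemize}

\begin{theorem}
\label{thm:main}
For each $\epsilon>0$ there are constants $R,c$ and a randomized algorithm with the following behavior. Given unordered trees $S,T$ with at most $n$ vertices and at most $\Delta\ge2$ children per vertex, in either cost model, it takes time $O(n^{1+\epsilon}(\Delta\log W)^{c})$ and returns a number $U\ge d(S,T)$. With probability at least $1-1/n$ we have $U\le R\cdot d(S,T)$.

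The same holds for the constrained distance with metric costs, and for the top-down distance with unit costs.
\end{theorem}

The factor $R$ is doubly exponential in a polynomial of $1/\epsilon$. Some dependence on $\Delta$ cannot be avoided. Comparing two stars includes minimum cost bipartite matching in an arbitrary metric, which needs $\Omega(n^2)$ oracle queries for any finite factor~\cite{BCIS05}. The case of unit costs and polynomially large degree remains open.

\medskip\noindent
{\bf Other related work.}
Constant factor approximations for strings in subquadratic time began with the quantum algorithm of Boroujeni {\em et al.}~\cite{BEGHS18} and the classical algorithm of Chakraborty {\em et al.}~\cite{CDGKS18}. The latter was extended to text searching in~\cite{CDK18,And18}. Kouck\'y and Saks~\cite{KS20} and Brakensiek and Rubinstein~\cite{BR20} reached time $n^{1+\epsilon}$ with an additive error, which Andoni and Nosatzki~\cite{AN20} removed. An almost linear time approximation scheme for unit costs was announced recently~\cite{OAI26}. For strings with metric costs, factor $3+\epsilon$ is known in subquadratic time~\cite{MTW26,DKK26}, with exponent $1.6$ in~\cite{DKK26}.

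For \emph{ordered} trees, the edit distance has an approximation scheme in time $\tO(n^2)$~\cite{BGHS19}, a $(3+\epsilon)$-approximation in time $O(n^{1.99})$~\cite{SS22}, and a $2^{O(\sqrt{\log n\log\log n})}$-approximation in almost linear time~\cite{HKNS26}. Our proof uses none of these algorithms as a subroutine. On paths it gives a short new proof of the theorem of~\cite{AN20}.

\medskip\noindent
{\bf Reduction to a table algorithm.}
We solve a pattern matching problem, which is better suited to recursion. A \emph{closed pattern} is a tree, possibly empty. An \emph{open pattern} is a tree with one special unlabeled leaf, its \emph{hole}. When two open patterns are compared, their holes must be matched.

Let $v$ be a vertex of a forest $Y$, and let $Y[v]$ be its subtree. For an ancestor $y$ of $v$, possibly $v$ itself, let $Y[y,v]$ be the open pattern obtained from $Y[y]$ by replacing $Y[v]$ with a hole. These are the open \emph{fragments at $v$}. The closed fragments at $v$ are $Y[v]$ and the empty tree. For a pattern $P$ define
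\[
\delta(P,v)=\min\{d(P,Z): Z \text{ is a fragment at $v$ of the same type as } P\}.
\]
A \emph{$K$-table} for $P$ against $Y$ is a function $z$ with $\delta(P,v)\le z(v)\le K\delta(P,v)$ for all $v\in Y$.

Throughout, $n,\Delta,W$ refer to the original input, $\tO$ hides factors $(\Delta\log(nW))^{O(1)}$, and all constants may depend on $\epsilon$. Let $\ell=\lceil\log_2^2(nW)\rceil$, and call a probability \emph{negligible} if it is at most $(nW)^{O(1)}2^{-\ell}$. A \emph{table algorithm} receives a pattern $P$ and a forest $Y$, each with at most $w$ vertices, and returns a function $z$ on $Y$. It has \emph{exponent} $\alpha$ if it always stops in time $\tO(w^{1+\alpha})$. It has \emph{quality} $K$ if it satisfies:
\begin{description}
\item[Soundness.] In every run, $z(v)\ge\delta(P,v)$ for all $v$.
\item[Completeness.] Except with negligible probability, $z$ is a $K$-table.
\end{description}

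\begin{theorem}
\label{thm:table}
For each integer $k\ge1$ there is a table algorithm of exponent $1/k$ and constant quality.
\end{theorem}

Theorem~\ref{thm:main} is derived from this in Section~\ref{sec:main}.

\subsection{Two speed-up routines}

Dynamic programming gives a table algorithm of exponent $1$. An outer speed-up routine lowers the exponent by a fixed amount, at the price of a worse constant quality, and we apply it a constant number of times. It cuts the pattern into about $q$ pieces and the forest into about $q$ windows, and it needs a table for all $q^2$ pairs. An inner speed-up routine, also applied a constant number of times, brings the cost of such a batch down to that of slightly more than $q$ single pairs.

\section{Preliminaries}

Every vertex counts as its own ancestor and descendant. For a forest or pattern $P$, the \emph{size} $|P|$ is the number of vertices and $\|P\|$ is their total weight. The hole contributes to neither. We write $\diff(P,Q)=\big|\|P\|-\|Q\|\big|$ and apply $\rho$ and $\omega$ to vertices through their labels. Both cost models satisfy $|\omega(a)-\omega(b)|\le\rho(a,b)$. A pattern of size $0$ is \emph{trivial}.

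\medskip\noindent
{\bf Mappings.}
A vertex set is \emph{lca-closed} if it contains the lowest common ancestor of any two of its members that lie in the same tree. A nonempty lca-closed subset of a tree has a \emph{top} vertex, which is an ancestor of all the others. A \emph{mapping} between patterns $P,Q$ of the same type is a bijection $\phi$ between lca-closed subsets with $\phi(\lca(x,x'))=\lca(\phi(x),\phi(x'))$. If the patterns are open, it must send hole to hole, at no cost. Its cost is the weight of the unmatched vertices of $P$ and $Q$ plus $\sum_x\rho(x,\phi(x))$. We take $d(P,Q)$ to be the least cost of a mapping.

\begin{proposition}
\label{prop:metric}
On patterns of one type, $d$ satisfies the triangle inequality, and $\diff(P,Q)\le d(P,Q)\le\|P\|+\|Q\|$.
\end{proposition}

\begin{proof}
An intersection of lca-closed sets is lca-closed, so the composition of two mappings is a mapping. A vertex $x$ that the first sends to a vertex $y$ left unmatched by the second costs $\omega(x)\le\rho(x,y)+\omega(y)$, and symmetrically. Matched vertices are handled by the triangle inequality for $\rho$. The lower bound follows from $|\omega(a)-\omega(b)|\le\rho(a,b)$. For the upper bound, match nothing except the holes.
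\end{proof}

This agrees with the definition by operations. Each operation is a mapping. Conversely, the vertices outside an lca-closed set can be deleted bottom-up, and each has at most one child when its turn comes.

\medskip\noindent
{\bf Fragments and tables.}
Comparing with the trivial fragment gives $\delta(P,v)\le\|P\|$, and the triangle inequality gives $|\delta(P,v)-\delta(Q,v)|\le d(P,Q)$. Let $\delta(P,Y)=\min_{v\in Y}\delta(P,v)$. Let $Z(P,v)$ be a fragment $Z$ at $v$, of the type of $P$, that minimizes $\diff(P,Z)$. It can be found by binary search over the ancestors of $v$. The next fact shows that one table entry is enough for all the fragments at $v$.

\begin{proposition}
\label{prop:fragment}
Every fragment $Z$ at $v$ of the type of $P$ satisfies
\[
d(P,Z)\le2\delta(P,v)+\diff(P,Z)\le3d(P,Z).
\]
Moreover, $d(P,Z(P,v))\le3\delta(P,v)$.
\end{proposition}

\begin{proof}
Let $Z^*$ attain $\delta(P,v)$. One of $Z,Z^*$ is a subtree of the other, so
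\[
d(Z^*,Z)\le\diff(Z^*,Z)\le\diff(Z^*,P)+\diff(P,Z)\le\delta(P,v)+\diff(P,Z).
\]
This gives the first inequality. The second follows from Proposition~\ref{prop:metric}. Finally, $\diff(P,Z(P,v))\le\diff(P,Z^*)\le\delta(P,v)$.
\end{proof}

A \emph{$K$-table with slack $e$} satisfies $\delta(P,v)\le z(v)\le K\delta(P,v)+e$.

\medskip\noindent
{\bf Decompositions, joints and pieces.}
Let $J$ be an lca-closed set of vertices of a pattern $P$, containing the hole if there is one. Its members are \emph{joints}, and the components of $P-J$ are \emph{pieces}. At most one joint has its parent in a given piece $C$, since the lca of two such joints would lie in $C$. If there is such a joint $x$, we say that $x$ is \emph{below} $C$ and view $C$ as an open pattern with hole $x$. Otherwise $C$ is a closed pattern. We call $J$ a \emph{decomposition} if, whenever $x$ is below $C$,
\begin{equation}
\label{eq:regular}
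P[x]\text{ contains the hole of }P,\qquad\text{or}\qquad\|P[x]\|\ge\|C\|.
\end{equation}
There are at most $\Delta|J|+1$ pieces.

\section{The dense/sparse method for strings}

The algorithm of~\cite{CDGKS18} cuts one string into short windows. A window is \emph{dense} if it is close to many substrings of the other string, and \emph{sparse} otherwise. Dense windows share a few pivots, and their distances follow from those of the pivots by the triangle inequality, as in~\cite{BEGHS18}. A random sparse window points to a few places where a longer window must be compared directly. In~\cite{KS20} this is done over a hierarchy of lengths, a slower approximation algorithm makes the direct comparisons, and the whole speed-up is then repeated. We use all of these techniques. In those papers positions are rounded to a grid, which causes an additive error.

Our algorithm does no rounding and has no distance thresholds. Three features make this possible.
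\begin{enumerate}
\item The batch size $q$ is a very small power of the input size. So we can store tables at \emph{every} vertex, and do $q^{O(1)}$ work per entry.
\item The pivot of a piece is its best occurrence in a random sample of the windows. As with the sampled centers of Thorup and Zwick~\cite{TZ05}, few windows contain a better occurrence. We then sample pieces in proportion to their distances from their pivots.
\item Different pieces may all have different pivots. But the pivots lie inside the sample, so they can be assembled from a small common set of blocks. Cheng, Huang and Zhang~\cite{CHZ25} use a similar replacement by parts of the other input for the Fr\'echet distance.
\end{enumerate}
None of this refers to a linear order. Permutations of siblings are dealt with inside one dynamic program.

\section{The core speed-up algorithm}

\begin{theorem}
\label{thm:speedup}
Let $k\ge1$ be an integer and $\beta=1/(k^2(k+1)(k+5))$. Suppose $\Slow$ is a table algorithm of constant quality and exponent $\alpha\in[1/k,1]$. Then there is a table algorithm $\Fast$ of constant quality and exponent $\max(\alpha-\beta,1/k)$.
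\end{theorem}

Lemma~\ref{lem:combine} below, with every vertex taken as a joint, is a table algorithm of exponent $1$. So $1/\beta$ applications of Theorem~\ref{thm:speedup} prove Theorem~\ref{thm:table}. We give the parameters, primitives and steps of $\Fast$ in Sections~\ref{sec:param}--\ref{sec:steps}, and analyze it in Sections~\ref{sec:random}--\ref{sec:finish}.

\subsection{Parameters and architecture}
\label{sec:param}

There is one free integer parameter $s\ge1$, chosen in Section~\ref{sec:finish}. Set
\[
t=s^k,\qquad q=t^{k+1},\qquad h=k^2(k+1).
\]
Since $\alpha\ge1/k$,
\begin{equation}
\label{eq:param}
t^\alpha\ge s,\qquad q^\alpha\ge st,\qquad s^h=q^k.
\end{equation}

A \emph{batch of width $w$} consists of at most $q$ patterns and at most $q$ nonempty forests, called \emph{texts}, all of size at most $w$. A batch algorithm returns a table for each pattern against each text. Its quality is defined as for table algorithms. We build batch algorithms $\Batch_0,\dots,\Batch_h$, all with the same $s,t,q$. $\Batch_0$ runs $\Slow$ on every pair, $\Batch_{i+1}$ calls $\Batch_i$ and $\Slow$, and $\Fast$ calls $\Batch_h$.

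\subsection{Three primitives}

The following lemmas are proved in Sections~\ref{sec:combine} and~\ref{sec:cut}.

\begin{lemma}[$\Cut$]
\label{lem:cut}
For a forest $F$ and an integer \emph{scale} $u\ge1$, there is a set $\mathcal C$ of $\tO(1+|F|/u)$ fragments with the following property. Given any fragment $Z$ of $F$, one can compute in time $\tO(|F|)$ a decomposition of $Z$ with $\tO(1+|F|/u)$ joints. All its pieces have size at most $u$, and all but $O(\Delta)$ of them belong to $\mathcal C$.
\end{lemma}

A pattern is a fragment of itself once its hole is viewed as an ordinary leaf, so $\Cut$ also decomposes patterns.

\begin{lemma}[$\Combine$]
\label{lem:combine}
Let $J$ be a decomposition of $P$, and let $Y$ be a forest.
\begin{enumerate}
\item Given a $K$-table with slack $e_C$ for each piece $C$ against $Y$, one can compute a $5K$-table with slack $2\sum_Ce_C$ for $P$ against $Y$, in time $\tO(|P|+(|J|+1)|Y|)$. The output is sound whenever the inputs are.
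\item $\sum_C\delta(C,Y)\le5\delta(P,Y)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[$\Scan$]
\label{lem:scan}
Suppose we have a batch algorithm of quality $K$. Given a scale $u$, a list of $a\ge1$ patterns of size at most $u$, and a forest $Y$, one can compute tables for all the patterns against $Y$ with quality $45K$. This takes
\[
\tO\big(\lceil a/q\rceil\cdot\lceil|Y|/(qu)\rceil\big)
\]
batches of width $64u$, and $\tO(a|Y|)$ further time.
\end{lemma}

The texts made by $\Scan$ have degree at most one more than $Y$, or two if that is larger, and their only new label is the blank. Calls are nested to constant depth, so all widths stay $O(n)$ and all degrees stay $\Delta+O(1)$.

\subsection{The steps of the algorithm}
\label{sec:steps}

{\bf The subroutine $\Batch_{i+1}$.}
Here $\Scan$ uses $\Batch_i$, and $K$ is a constant bounding the qualities of both $\Scan$ and $\Slow$. Let the batch have width $w$. If $w<st$, run $\Batch_0$. Otherwise let $Y$ be the disjoint union of the texts, let $u_1=\lceil w/s\rceil$ and $u_2=\lceil w/(st)\rceil$, and do the following.

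\begin{enumerate}
\item \emph{Pieces.} $\Cut$ every pattern at scale $u_1$.

\item \emph{Pivots.} Draw $q/t$ texts independently and uniformly, and let $Y^*$ be their union. $\Scan$ all pieces against $Y^*$ at scale $u_1$. For a piece $C$, let $r_C$ be the smallest entry of its table, attained at $v_C$. The \emph{pivot} of $C$ is the fragment $Z_C=Z(C,v_C)$ of $Y^*$. For a pattern $P$, let $r(P)$ be the sum of $r_C$ over its pieces.

\item \emph{Blocks.} $\Cut$ every pivot, as a fragment of $Y^*$, at scale $u_2$. Call the resulting pieces \emph{blocks}. $\Scan$ the distinct blocks against $Y$ at scale $u_2$.

\item \emph{Dense tables.} For each piece $C$, $\Combine$ the tables of the blocks into a table for $Z_C$ against $Y$. Add $3r_C$ to every entry and use the result as a table for $C$. For each pattern $P$, $\Combine$ the tables of its pieces into a table $z_P$ against $Y$.

\item \emph{Probes.} For each $P$ with $r(P)>0$, draw $\ell$ of its pieces independently, taking $C$ with probability $r_C/r(P)$. $\Scan$ all these \emph{probes} against $Y$ at scale $u_1$. A text $X$ is \emph{flagged for $P$} if the new table of some probe $C$ of $P$ has an entry smaller than $r_C/K$ in $X$.

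\item \emph{Direct comparisons.} For each $P$, run $\Slow$ on $P$ and each text flagged for $P$, stopping after $t\ell^2$ texts. Overwrite $z_P$ on these texts with the results. Return the tables $z_P$.
\end{enumerate}

\noindent
{\bf The algorithm $\Fast$.}
Given $P$ and $Y$ of size at most $w$, $\Cut$ $P$ at scale $\lceil w/q\rceil$. $\Scan$ the pieces against $Y$ at that scale using $\Batch_h$, and $\Combine$ their tables.

\subsection{The random choices}
\label{sec:random}

Call a piece $C$ \emph{sparse for} a text $X$ if $\delta(C,X)<r_C/K^2$. A run of $\Batch_{i+1}$ is \emph{successful} if the following hold.
\begin{description}
\item[(S1)] All calls of $\Scan$ and $\Slow$ return $K$-tables.
\item[(S2)] For every piece $C$, fewer than $t\ell$ texts $X$ have $\delta(C,X)<\delta(C,Y^*)$.
\item[(S3)] For every $P$ with $r(P)>0$ and every text $X$, if the pieces sparse for $X$ contribute at least half of $r(P)$, then one of them is a probe.
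\end{description}

There are polynomially many calls, so (S1) fails with negligible probability. For (S2), fix $C$, which is determined before the texts are drawn, and sort the texts by $\delta(C,\cdot)$. A failure means that the sample misses the first $t\ell$ of them. This has probability at most $(1-t\ell/q)^{q/t}\le e^{-\ell}$. For (S3), condition on Step~2. Each pair $(P,X)$ then fails with probability at most $2^{-\ell}$. So the run is successful except with negligible probability.

\subsection{Correctness}

\begin{lemma}
\label{lem:quality}
$\Batch_{i+1}$ has quality $400K^3$.
\end{lemma}

\begin{proof}
This is clear if $w<st$, so assume that Steps 1--6 are run.

{\bf Soundness.} In every run $r_C\ge\delta(C,v_C)$, so Proposition~\ref{prop:fragment} gives $d(C,Z_C)\le3r_C$. Hence $|\delta(C,v)-\delta(Z_C,v)|\le3r_C$ for all $v$. It follows that the table for $C$ in Step~4 is sound, and so is $z_P$. Step~6 writes only sound entries.

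{\bf Completeness.} Suppose the run is successful. In Step~4 the table for $Z_C$ is a $5K$-table. So the table for $C$ is at most
\[
5K(\delta(C,v)+3r_C)+3r_C\le5K\delta(C,v)+18Kr_C.
\]
By Lemma~\ref{lem:combine}(1), after Step~4 we have
\begin{equation}
\label{eq:dense}
z_P(v)\le25K\,\delta(P,v)+36K\,r(P).
\end{equation}
This suffices if $r(P)=0$, so let $r(P)>0$.

If a probe $C$ flags $X$, then $\delta(C,X)<r_C/K\le\delta(C,Y^*)$. By (S2), at most $t\ell^2$ texts are flagged for $P$. Thus $\Slow$ supplies a $K$-table on every flagged text.

Now let $X$ be a text that is not flagged for $P$. A probe sparse for $X$ would have flagged it. So by (S3) the pieces that are not sparse for $X$ contribute at least half of $r(P)$. Lemma~\ref{lem:combine}(2) gives, for every $v\in X$,
\[
5\delta(P,v)\ge\sum_C\delta(C,X)\ge\frac{r(P)}{2K^2}.
\]
With (\ref{eq:dense}) this yields $z_P(v)\le(25K+360K^3)\,\delta(P,v)$.
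\end{proof}

As $h$ is constant, $\Batch_h$ has constant quality. By Lemmas~\ref{lem:scan} and~\ref{lem:combine}, so does $\Fast$.

\subsection{Time analysis}

\begin{lemma}
\label{lem:time}
For $0\le i\le h$, $\Batch_i$ handles a batch of width $w$ in time
\[
\tO\big(b_i\,w^{1+\alpha}+q^5s^i\,w\big),\qquad\text{where }b_i=q^2s^{-i/k}+qt.
\]
\end{lemma}

\begin{proof}
The case $i=0$ is immediate. Assume the bound for $i$ and consider $\Batch_{i+1}$. If $w<st$, the time is $\tO(q^2w^2)=\tO(q^3w)$. Otherwise $u_1\le2w/s$ and $u_2\le2w/(st)$.

We have $|Y|\le qw$ and $|Y^*|\le qw/t$. There are $\tO(qs)$ pieces, and hence $\tO(qs)$ pivots. By Lemma~\ref{lem:cut}, the number of distinct blocks is
\[
\tO(1+|Y^*|/u_2)+O(\Delta)\cdot\tO(qs)=\tO(qs).
\]
There are at most $q\ell$ probes. By Lemma~\ref{lem:scan}, the three scans make the following calls to $\Batch_i$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
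Step & patterns & size of forest & width & number of calls\\ \hline
2 & $\tO(qs)$ & $qw/t$ & $O(w/s)$ & $\tO(s)$\\
3 & $\tO(qs)$ & $qw$ & $O(w/(st))$ & $\tO(s^2t)$\\
5 & $\tO(q)$ & $qw$ & $O(w/s)$ & $\tO(s)$
\end{tabular}
\end{center}
Up to $\tO$ factors, the first terms of their running times add up to
\[
b_iw^{1+\alpha}\big(s^{-\alpha}+s^{1-\alpha}t^{-\alpha}\big)\le2b_is^{-\alpha}w^{1+\alpha}\le2b_{i+1}w^{1+\alpha},
\]
where we used (\ref{eq:param}). The second terms add up to $\tO(q^5s^{i+1}w)$.

Step~6 makes $\tO(qt)$ calls to $\Slow$, which cost $\tO(b_{i+1}w^{1+\alpha})$. The remaining work is dominated by running $\Combine$ on the pivots. There are $\tO(qs)$ of them, with $\tO(qs)$ joints each, so this takes time $\tO(q^2s^2\cdot qw)=\tO(q^5w)$.
\end{proof}

\subsection{Choosing $s$ and finishing the proof of Theorem~\ref{thm:speedup}}
\label{sec:finish}

On inputs of size at most $w$, $\Fast$ uses $s=\lfloor w^\beta\rfloor\ge w^\beta/2$. Then $q^{k+5}=s^{k(k+1)(k+5)}\le w^{1/k}$, and in particular $q\le w$. There are $\tO(q)$ pieces, so $\Scan$ makes $\tO(1)$ calls to $\Batch_h$, of width $O(w/q)$. All other work takes time $\tO(qw)$. By (\ref{eq:param}) we have $b_h\le2qt$, so the total time is
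\[
\tO\big(qt(w/q)^{1+\alpha}+q^{k+5}w\big)
=\tO\big(w^{1+\alpha}/s+w^{1+1/k}\big)
=\tO\big(w^{1+\alpha-\beta}+w^{1+1/k}\big).
\]
This proves Theorem~\ref{thm:speedup}.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

Take an integer $k>1/\epsilon$, and run the algorithm of Theorem~\ref{thm:table}, of quality $K$, on the closed pattern $S$ and the forest $T$. Let $v$ be the root of $T$, and return $U=2z(v)+\diff(S,T)$. By Proposition~\ref{prop:fragment}, $U\ge d(S,T)$ always, and $U\le(2K+1)d(S,T)$ except with negligible probability. That probability is below $1/n$ once $n$ exceeds a constant, and smaller inputs are solved by brute force. The other two distances reduce to this one.

\medskip\noindent
{\bf The constrained distance.}
A \emph{constrained mapping}~\cite{Zha96} is a bijection $\phi$ between arbitrary vertex sets of $S$ and $T$ with two properties. It preserves the ancestor relation in both directions. For matched $x_1,x_2,x_3$, the vertex $\lca(x_1,x_2)$ is a proper ancestor of $x_3$ if and only if the same holds for the images. The cost is defined as before, and the constrained distance is the least cost.

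Form $S^\circ$ by giving each vertex $x$ a single blank child $x^\circ$, which adopts the children of $x$. Form $T^\circ$ likewise. We claim that the constrained distance equals $d(S^\circ,T^\circ)$.

For original vertices $x_1,x_2,x_3$, the statement that $\lca(x_1,x_2)$ is a proper ancestor of $x_3$ has the same truth value in $S$ and in $S^\circ$. So a mapping from $S^\circ$ to $T^\circ$, restricted to pairs of original vertices, is a constrained mapping. Its cost is unchanged, because matching a vertex to a blank costs its weight.

Conversely, let $\phi$ be a constrained mapping. For all incomparable matched $x_1,x_2$, add the pair of blanks $\lca(x_1,x_2)^\circ$ and $\lca(\phi(x_1),\phi(x_2))^\circ$. Domain and image are now lca-closed. For a vertex $y$ in either, let $A(y)$ be the set of matched original vertices in its subtree. Then $y$ is the lca of $A(y)$, so $y$ is an ancestor of $y'$ exactly when $A(y)\supseteq A(y')$. By the two properties of $\phi$, every old or new pair $(x,y)$ has $A(y)=\phi(A(x))$. Hence the pairs form a bijection that preserves ancestry in both directions, and therefore preserves lca's. The added pairs cost nothing.

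\medskip\noindent
{\bf The top-down distance.}
This is the least unit cost of a mapping whose domain and image are closed under taking parents. For unlabeled trees it is $|S|+|T|$ minus twice the size of a largest common rooted subtree.

Add to each label the depth of its vertex. Use unit weights, and let $\rho$ charge $1$ for different symbols plus $3n$ for different depths. Every top-down mapping keeps its cost. An optimal mapping $\phi$ preserves depth, since the empty mapping costs at most $2n$.

Suppose a matched vertex $x$ has an unmatched parent $p$. The parent $p'$ of $\phi(x)$ is also unmatched, as its preimage would be an ancestor of $x$ at the depth of $p$. By lca-closure, all matched descendants of $p$ are descendants of $x$, and likewise for $p'$. So the pair $(p,p')$ can be added, which lowers the cost. This contradiction, and its symmetric version, show that $\phi$ is a top-down mapping. Thus the top-down distance equals $d$ for the new labels.

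\section{Combining tables}
\label{sec:combine}

We prove Lemma~\ref{lem:combine}. Let $z_C$ be the table of the piece $C$. If $P$ is empty we return the zero table, so assume it is not.

\medskip\noindent
{\bf The recurrence.}
A \emph{node} is a joint or the root of a piece. The children of a joint are nodes. A node $x$ is \emph{open} if $P[x]$ contains the hole of $P$, and \emph{closed} otherwise.

Fix $v\in Y$. A \emph{state} is a pair $(x,y)$ of a node and a vertex of $Y$, where $y$ must be an ancestor of $v$ if $x$ is open. Let $Y_y$ denote $Y[y,v]$ if $x$ is open and $Y[y]$ otherwise, and put $D(x,y)=d(P[x],Y_y)$. Define $f(x,y)$ as the least of the following quantities, allowing only terms whose arguments are states.

\begin{enumerate}
\item[(R1)] $\|P[x]\|+\|Y[y]\|$ if $x$ is closed, and $0$ if $x$ is the hole and $y=v$.
\item[(R2)] $f(x,y')+\|Y[y,y']\|$, for a child $y'$ of $y$.
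\item[(R3)] $f(x',y)+\|P[x]\|-\|P[x']\|$, if $x$ is a joint and $x'$ is a child of $x$ that is open if $x$ is.
\item[(R4)] If $x$ is a joint other than the hole: $\rho(x,y)$ plus the cost of a partial matching between the children of $x$ and those of $y$. A matched pair costs its value of $f$, an unmatched child costs the weight of its subtree, and an open child must be matched.
\item[(R5)] $2z_C(y)+\diff(C,Y[y])$, if $x$ is the root of a closed piece $C$.
\item[(R6)] $f(x',y')+2z_C(y')+\diff(C,Y[y,y'])$ for $y'\in Y[y]$, if $x$ is the root of an open piece $C$ and $x'$ is the joint below $C$.
\end{enumerate}

Let $x_0$ be the root of $P$. We output $z(v)=\min(\|P\|,f(x_0,v))$ if $P$ is closed, and $z(v)=\min_yf(x_0,y)$ if $P$ is open. The bounds in part~(1) follow from the next statement.

\begin{proposition}
Let $E(x)$ be the sum of $e_C$ over the pieces in $P[x]$. Then
\[
D(x,y)\le f(x,y)\le5K\,D(x,y)+2E(x).
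\]
\end{proposition}

\begin{proof}
Both bounds are proved by induction, bottom-up in $x$ and $y$.

For the lower bound, each of (R1)--(R4) builds a mapping from mappings for its arguments, at no more than the stated cost. In (R5) and (R6), Proposition~\ref{prop:fragment} shows that the terms involving $C$ are at least $d(C,Y[y])$ and $d(C,Y[y,y'])$ respectively. For (R6), take a mapping from $C$ to $Y[y,y']$ and replace the pair of holes by a mapping from $P[x']$ to $Y_{y'}$. The result is a mapping from $P[x]$ to $Y_y$. Only the soundness of the tables $z_C$ is used here.

For the upper bound, let $\phi$ be an optimal mapping from $P[x]$ to $Y_y$, and write $D=D(x,y)$. If $\phi$ is empty, (R1) gives $D$. Otherwise there are three cases.

\emph{The node $x$ is a joint.} Let $a$ be the top of the domain, so that $\phi(a)$ is the top of the image. If $a\ne x$, the domain lies under one child of $x$, and we use (R3). If $\phi(a)\ne y$, we use (R2). Otherwise $\phi(x)=y$. If $x$ is the hole, (R1) applies. If not, note that two matched proper descendants of $x$ lie under different children of $x$ exactly when their lca is $x$. So $\phi$ splits along a partial matching of the children, and we use (R4). In each instance $D$ is at least the chosen expression with $D(\cdot,\cdot)$ in place of $f$, and induction applies.

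\emph{The node $x$ is the root of a closed piece $C$.} Then (R5) is at most $(2K+1)D+2e_C$.

\emph{The node $x$ is the root of an open piece $C$, with $x'$ below it.} Suppose first that $\phi$ matches no vertex of $P[x']$. Then $x$ is closed, and (\ref{eq:regular}) gives $D\ge\|P[x']\|\ge\|C\|$. Hence $\|P[x]\|\le2D$ and $\|Y[y]\|\le3D$, so (R1) is at most $5D$.

Otherwise let $a$ be the top matched vertex of $P[x']$, and let $y'=\phi(a)$. The matched vertices of $P[x']$ are exactly those sent into $Y_{y'}$. For a matched $c\in C$ we have $\lca(c,x')=\lca(c,a)$, and this vertex is sent to $\lca(\phi(c),y')$. So $\phi$ splits into a mapping from $P[x']$ to $Y_{y'}$ and a mapping from $C$ to $Y[y,y']$, which gives
\[
D\ge D(x',y')+d(C,Y[y,y']).
\]
The last two terms of (R6) add up to at most $(2K+1)\,d(C,Y[y,y'])+2e_C$, and induction applies to the first.
\end{proof}

\noindent
{\bf Proof of part (2).}
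Run the recurrence with the exact tables $z_C=\delta(C,\cdot)$, so that $z(v)\le5\delta(P,v)$. Whenever a rule discards a piece $C$, it pays $\|C\|\ge\delta(C,Y)$. Whenever it uses the table of $C$, it also pays at least $\delta(C,Y)$. By induction, $f(x,y)$ is at least the sum of $\delta(C,Y)$ over the pieces in $P[x]$. The quantity $\|P\|$ is also at least the sum over all pieces. Hence $\sum_C\delta(C,Y)\le z(v)\le5\delta(P,v)$ for all $v$.

\medskip\noindent
{\bf Running time.}
There are $\tO(|J|+1)$ nodes. The values at closed nodes do not depend on $v$, and we compute them bottom-up. Rule (R4) is an assignment problem of size $O(\Delta)$. In (R6) we have
\[
\diff(C,Y[y,y'])=\big|\|C\|+\|Y[y']\|-\|Y[y]\|\big|.
\]
Once the sign is fixed, the expression is a function of $y$ plus a function of $y'$. Ancestry is expressed by preorder and postorder numbers, and the sign by a comparison of subtree weights. So the minimum over $y'$ takes two range minimum queries in dimension three. A static range tree answers these in polylogarithmic time.

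For an open node, each of (R2), (R3), (R4) and (R6) has exactly one open argument. Its other terms do not depend on $v$. In (R4) we minimize them separately for each choice of the open argument. So these rules are the weighted edges of an acyclic graph on the pairs $(x,y)$ with $x$ open, and the graph does not depend on $v$. Edges never move $y$ downward, so every pair reachable from $(\text{hole},v)$ is a state for $v$.

Thus $z(v)$ is the distance from $(\text{hole},v)$ to the set of pairs $(x_0,\cdot)$. One backward sweep finds these distances for all $v$. The edges of (R6) are again handled by range queries, now over ancestors. Each node takes time $\tO(|Y|)$. This completes the proof of Lemma~\ref{lem:combine}.

\section{Cutting and scanning}
\label{sec:cut}

\subsection{Proof of Lemma~\ref{lem:cut}}

Go through $F$ bottom-up. Whenever the remaining part of the current subtree has at least $u$ vertices, select its root and remove that part. Let $J$ be the lca-closure of the selected vertices. Then $|J|\le2|F|/u$, and the components of $F-J$ have fewer than $u$ vertices.

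Let the \emph{class} of $y$ be $\lfloor\log_2\|F[y]\|\rfloor$, or $-\infty$ if that weight is zero. There are $O(\log(nW))$ classes. For each component with a joint below it, walk from the joint up to the root of the component. Add to $J$ every vertex whose class differs from that of the previous vertex. The set $J$ stays lca-closed and has size $\tO(|F|/u)$. Now if $x$ is below a component $C$, the root of $C$ has the class of $x$, so $\|C\|\le\|F[x]\|$. Let $\mathcal C$ consist of the components whose root is a child of a joint. There are at most $\Delta|J|$ of them.

Given a fragment $Z$, use the joints of $J$ that lie in $Z$. If $Z$ is open, add the hole, and also the lowest vertex of the form $\lca(\text{hole},x)$ with $x\in J\cap Z$ other than the hole, if there is one. The resulting set is lca-closed.

Each piece of $Z$ lies in a component of $F-J$. If the joint $x$ below a piece does not have the hole in its subtree, then $x\in J$ and $Z[x]=F[x]$, so (\ref{eq:regular}) holds. A component that meets $Z$ is itself a piece of $Z$ and a member of $\mathcal C$, unless it contains the root of $Z$, the parent of the hole, or the added joint. These three components yield $O(\Delta)$ pieces. \qed

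\subsection{Proof of Lemma~\ref{lem:scan}}

We first cover all fragments of small size by a few windows.

\begin{proposition}
\label{prop:windows}
Given a forest $F$ and $m\ge1$, one can construct in linear time $O(1+|F|/m)$ forests of size at most $4m$, called \emph{windows}, and assign to each vertex $v$ a copy of $v$ in some window. Every fragment at $v$ of size at most $m$ is also a fragment at that copy.
\end{proposition}

\begin{proof}
Write $\sz(v)=|F[v]|$, and call $v$ \emph{big} if $\sz(v)>m$. If $v$ is not big, the fragments in question lie in the maximal subtree of size at most $2m$ that contains $v$. Take all these maximal subtrees. They are disjoint.

Link each big vertex to its parent if it has no big sibling. This partitions the big vertices into vertical \emph{chains}. A nontrivial fragment of size at most $m$ at a big vertex $v$ is open, and it contains no whole subtree of a big vertex. So it is $F[y,v]$ with $y$ on the chain of $v$.

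Group the vertices of each chain by $i=\lfloor\sz(v)/m\rfloor$. For a group with lowest vertex $b$, let $a$ be the highest vertex of the chain with $\sz(a)<(i+2)m$. Take the tree $F[a]$ with the proper descendants of $b$ removed. It has size at most $2m$, and it contains the required fragments of all vertices of the group.

A big vertex lies in at most two of these chain trees. Any other vertex lies only in chain trees that contain its lowest big ancestor. So all the trees taken have total size at most $3|F|$. Pack them greedily into forests of size at most $4m$.
\end{proof}

With metric costs, a small pattern may be close to a fragment with many light vertices. We remove such vertices first, as is done for light characters of strings in~\cite{Kus19}.

\begin{proposition}
\label{prop:light}
Assume metric costs. Given $Y$ and $u$, one can construct in time $\tO(|Y|)$ a forest $Y'$ of size $\tO(|Y|)$ with the following property. For any fragment $Z$ of $Y$, one can find in time $\tO(1)$ a pattern $Z'$ of the same type and a number $e$ such that:
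\begin{enumerate}
\item $Z'$ is trivial or is a fragment of $Y'$ of size at most $16u$;
\item $d(Z,Z')\le e\le3d(P,Z)$ for every pattern $P$ of that type with $|P|\le u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau$ range over the powers of two in $[1,2W]$. Call a vertex \emph{heavy} if its weight is at least $\tau$, and \emph{light} otherwise. Let $H$ be the lca-closure of the heavy vertices, viewed as a forest under the ancestor order. Insert a blank vertex $\hat y$ directly above each $y\in H$, and attach one blank leaf to $y$ and one to $\hat y$. Call the result $Y_\tau$, and let $Y'$ be the disjoint union of the forests $Y_\tau$. If $Y[x]$ meets $H$, let $g(x)=\hat y$, where $y$ is the top of $H\cap Y[x]$.

Given $Z$, take the least $\tau$ for which $Z$ has at most $2u$ heavy vertices, and let $e$ be the weight of its light vertices. Both are found from subtree sums. If $\tau=1$, then $e=0$. Otherwise $Z$ has more than $2u$ vertices of weight at least $\tau/2$. A mapping to $P$ matches at most $u$ vertices of $Z$ besides the hole. Hence $d(P,Z)\ge u\tau/2$, and $e\le d(P,Z)+u\tau\le3d(P,Z)$.

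If $Z$ has no heavy vertex, let $Z'$ be trivial. Otherwise, if $Z=Y[a]$, let $Z'=Y_\tau[g(a)]$. If $Z=Y[a,v]$, let $x$ be the lowest ancestor of $v$ whose subtree meets $H$, and let $Z'=Y_\tau[g(a),v']$, where
\[
v'=\begin{cases}
g(v)&\text{if }x=v,\\
\text{the blank leaf attached to }x&\text{if }x\ne v\text{ and }x\in H,\\
\text{the blank leaf attached to }g(x)&\text{otherwise.}
\end{cases}
\]
These vertices can be tabulated in advance. Match the vertices of $H\cap Z$ to themselves, and hole to hole. In the last case, also match $x$ to the blank $g(x)$. This is a mapping, and its cost is the weight of $Z\setminus H$, which is at most $e$.

Each light vertex of $H\cap Z$ is a branching point of the set formed by the heavy vertices of $Z$ and its hole. So $|H\cap Z|\le4u$, and $|Z'|\le4|H\cap Z|\le16u$.
\end{proof}

We can now describe $\Scan$. With metric costs, take $Y'$ from Proposition~\ref{prop:light}. With unit weights, take $Y'=Y$. Apply Proposition~\ref{prop:windows} to $Y'$ with $m=16u$. This gives $\tO(1+|Y|/u)$ windows of size at most $64u$. Split the patterns and the windows into groups of $q$, and run the batch algorithm on every pair of groups.

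For a pattern $P$ and a vertex $v\in Y$, let $Z=Z(P,v)$. With metric costs, obtain $Z'$ and $e$ from Proposition~\ref{prop:light}. With unit weights $|Z|\le2u$, and we take $Z'=Z$ and $e=0$. If $Z'$ is trivial, put $d'=\|P\|$. Otherwise $Z'$ is a fragment at a known vertex $v'$ of a window, where $P$ has a table $z'$, and we put $d'=2z'(v')+\diff(P,Z')$. Output $z(v)=d'+e$.

By Proposition~\ref{prop:fragment}, we always have $z(v)\ge d(P,Z')+e\ge d(P,Z)\ge\delta(P,v)$. If the batches return $K$-tables, then
\[
z(v)\le3K\big(d(P,Z)+e\big)+e\le15K\,d(P,Z)\le45K\,\delta(P,v).
\]
Each entry takes time $\tO(1)$. This completes the proof of Lemma~\ref{lem:scan}. \qed

\end{document}
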